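\documentclass{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cZ}{\mathcal{Z}}

\title{Automaticity of free-by-cyclic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\phi$ be an automorphism of a finitely generated free group $F$. We show that $F\rtimes_\phi\Z$ is automatic if and only if no power of $\phi$ has a \emph{trap}, a configuration of commuting elements modelled on the one in Gersten's group. This answers the automatic half of a question of Bridson and Vogtmann. It follows that automaticity is decidable among free-by-cyclic groups, and that every CAT(0) free-by-cyclic group is automatic.
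\end{abstract}

\tableofcontents

\section{Introduction}

A graph of groups often inherits a geometric structure from its vertex groups, provided that the structures on the two sides of each edge can be made to agree. For 2-ended edge groups, this is a question of scale. Robbio and Spriano \cite{RS} turned this observation into a criterion for hierarchical hyperbolicity. They give one common scale to each commensurability class of edge groups, which they call a \emph{linear parametrization}, and they build the vertex structures around it. When no such scale exists, they find a finite algebraic obstruction. We borrow their term for a similar choice of scales, for a different class of groups and a different property.

A \emph{free-by-cyclic group} is a group $G=F\rtimes_\phi\Z$ with $F$ free of finite rank. All such groups satisfy a quadratic isoperimetric inequality \cite{BG}. Some are known to be automatic: the hyperbolic ones \cite{Bri}, the 3-manifold groups \cite{ECH}, and the cocompactly cubulated ones \cite{NR}. On the other hand, Gersten found one that is not CAT(0) \cite{Ger}, and Brady, Bridson and Reeves announced examples that are not automatic (see the introduction of \cite{BG}). Bridson and Vogtmann \cite{BV} asked for a classification of the $\phi$ for which $G$ is automatic, and of those for which it is CAT(0). We give the first classification. Before stating it, we list some consequences.

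\begin{corollary}\label{cor:intro}
Let $G=F\rtimes_\phi\Z$.
\begin{enumerate}
\item There is an algorithm that, given $\phi$, decides whether $G$ is automatic.
\item If $G$ acts properly by semisimple isometries on a complete CAT(0) space, then $G$ is automatic.
\item Suppose that no subgroup $\Z^2\le G$ contains three pairwise independent elements whose centralisers contain non-abelian free groups. Then $G$ is automatic.
\end{enumerate}
\end{corollary}

The hypothesis of (3) is an absence of branching, of the kind that Bongiovanni, Ghosh, G\"ultepe and Hagen use to characterise hierarchical hyperbolicity \cite{BGGH}. It does not force $G$ to be CAT(0) \cite{Del}.

Let $\chi\colon G\to\Z$ be the projection. For $N\geq1$, write $G_N=\chi^{-1}(N\Z)=F\rtimes_{\phi^N}\Z$, equipped with $\chi/N$.

\begin{defn}[\textbf{Trap}]
An element $z\in G$ is \emph{monic} if $\chi(z)=1$. A monic element is a \emph{fibre} if its centraliser in $F$ is non-abelian. We say that $z$ is \emph{between} $z'$ and $z''$ if
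\[z'=zu^{-i},\qquad z''=zu^{j}\]
for some $i,j>0$ and some $1\neq u\in F$ commuting with $z$. A \emph{trap} is a non-empty, conjugation-invariant set of fibres, each of which is between two members of the set.
\end{defn}

Thus fibres correspond to the automorphisms in the outer class of $\phi$ whose fixed subgroup has rank at least two. The following is our main result.

\begin{thm}\label{thm:main}
Let $G$ be a free-by-cyclic group. The following are equivalent.
\begin{enumerate}
\item $G$ is automatic.
\item None of the groups $G_N$ contains a trap.
\end{enumerate}
Moreover, it is enough to check (2) for one sufficiently divisible $N$.
\end{thm}

There is no assumption on the growth of $\phi$. A more detailed version is Theorem~\ref{thm:prepared}.

\begin{example}
Let $t$ be the stable letter. In Gersten's group, $\phi$ is given by $a\mapsto a$, $b\mapsto ba$, $c\mapsto ca^2$. The element $t$ is a fibre, since it commutes with $a$ and $bab^{-1}$. The elements $t,at,a^2t$ are conjugate, so their class is a trap.

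In contrast, let $\phi$ be given by $a\mapsto a$ and $b_i\mapsto a^ib_ia^{-i}$ for $i=0,1,2$. There are again three commuting fibres, namely the $a^{-i}t$. This group is CAT(0), as one sees by attaching three tori to a flat torus along closed geodesics, so it is automatic. Branching alone is therefore not an obstruction.
\end{example}

\textbf{Idea of the proofs:} Relative hyperbolicity reduces the construction to polynomially growing automorphisms, whose mapping tori split repeatedly over cyclic groups with monic generators. As in \cite{RS}, we choose one scale for each conjugacy class of edge groups before building anything. Here the requirement on the scales is strict convexity in every flat, and it can be met when there is no trap.

We then use normal forms in which edge group elements are pushed towards the base point. With our scales, a perturbation of the endpoint shrinks geometrically as it is pushed back. Rounding errors can still propagate arbitrarily far, like carries in addition. We absorb them by allowing small corrections at a high cost and choosing the cheapest normal form.

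Conversely, the length of normal forms in an automatic group has an asymptotic slope along each fibre. In a trap, the maximal slope spreads from one line to an arbitrarily wide fan of lines. This contradicts the fact that sublevel sets of the length function are undistorted.

Several ingredients come from earlier work. Pushing edge group elements to one side is the method of \cite{BGSS} and \cite[Chapter 12]{ECH}, and our combings from a line are automatic coset systems \cite{HH}. The corrections in Lemma~\ref{lem:block} are a finite-state version of the quasimorphisms of \cite{HRSS}. The regularity arguments use falsification by fellow travellers \cite{NS}. Axial projections are a form of the contraction property of \cite{MM}. Comparing lengths of conjugate elements in a flat is Gersten's argument \cite{Ger}.

\subsection{Questions}

\textbf{Biautomaticity:} Our normal forms depend strongly on their initial point, and in general they do not give a biautomatic structure.

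\begin{question}
Is every automatic free-by-cyclic group biautomatic?
\end{question}

\textbf{The CAT(0) case:} We do not settle the other half of the question of Bridson and Vogtmann. See \cite{Del} for rank three.

\begin{question}
Which free-by-cyclic groups satisfying the conditions of Theorem~\ref{thm:main} are CAT(0)?
\end{question}

\section{Graphs of groups and layered groups}

Every free-by-cyclic group comes with its homomorphism $\chi$, and we allow $\ker\chi$ to be trivial. Roots in free groups are unique, so an element that commutes with a non-trivial power of $u\in\ker\chi$ commutes with $u$. The word \emph{bounded} refers to a bound that depends only on the finitely many choices made so far. The letter $C$ denotes such a bound, and it may change from line to line.

\subsection{Layered groups}

\begin{defn}
We define \emph{layered} free-by-cyclic groups inductively. A group $P$ is layered if $\ker\chi=1$. It is also layered if it splits as a graph of groups with one edge, where the edge group has a monic generator and the vertex groups are layered with respect to the restrictions of $\chi$.

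We fix such a system of splittings. The \emph{edge generators} of $P$ are the conjugates of the monic generators of the edge groups at all stages.

A free-by-cyclic group is \emph{prepared} if it is hyperbolic relative to a finite family of subgroups that are layered with respect to the restrictions of $\chi$. The family may be empty, or consist of the whole group.
\end{defn}

Inductions on layered groups will be on the number of splittings. The following combines two known results.

\begin{thm}\label{thm:structure}
For every free-by-cyclic group $G$ there is $N_0$ such that $G_N$ is prepared whenever $N_0$ divides $N$.
\end{thm}

\begin{proof}
By \cite{GL,Gho,DL}, the group $G$ is hyperbolic relative to finitely many subgroups $F_i\rtimes\langle t_i\rangle$, where $F_i\le F$ is finitely generated, $\chi(t_i)>0$, and $t_i$ induces a polynomially growing outer automorphism of $F_i$. If every $\chi(t_i)$ divides $N$, then $G_N$ is hyperbolic relative to finitely many conjugates of the groups $F_i\rtimes\langle t_i^{N/\chi(t_i)}\rangle$.

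By \cite[Theorem 1.1 and Section 3]{BFH}, a polynomially growing outer automorphism has a power represented by a homotopy equivalence $f$ of a finite graph with the following form. It fixes the vertices, and the edges can be ordered so that $f(E_k)=v_kE_ku_k$, where $u_k,v_k$ are loops in earlier edges. Further powers have the same form. Remove the last edge and form the mapping torus of the restriction of $f$. The mapping torus of $f$ is obtained from it by attaching an annulus along two monic loops. By induction, its fundamental group is layered.
\end{proof}

\subsection{The tree of spaces}

Let $P$ be layered, and let $T$ be the Bass--Serre tree of its first splitting. The stabiliser of an edge $e$ has a unique monic generator $z_e$.

Let $X$ be the associated tree of spaces, a locally finite graph on which $P$ acts freely and cocompactly. We call its vertices \emph{points}. It contains a Cayley graph $X_v$ of a vertex group for each vertex $v$ of $T$. For an oriented edge $e$ ending at $v$, there is an orbit $m_e\subseteq X_v$ of $\langle z_e\rangle$, and edges called \emph{rungs} join $m_{\bar e}$ bijectively to $m_e$. After multiplying the stable letter by a power of an edge generator, we obtain a \emph{height} function $\chi\colon X\to\Z$ that is constant on rungs and satisfies $\chi(ax)=\chi(a)+\chi(x)$.

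A point is \emph{beyond} $e$ if it lies over the component of $T-e$ containing the terminal vertex of $e$. We define a retraction $r_v\colon X\to X_v$ as follows. If $e$ starts at $v$, then each point beyond $e$ is sent to the point of $m_{\bar e}$ with the same height. This map is Lipschitz and equivariant under the stabiliser of $v$.

\begin{lemma}\label{lem:basic}
Let $P$ be layered.
\begin{enumerate}
\item No non-trivial element of $\ker\chi$ fixes an edge of $T$. Two hyperbolic elements commute if their axes share a segment longer than the sum of their translation lengths.
\item Vertex groups and cyclic subgroups are undistorted.
\item If $z\neq z'$ are monic, then there are $\epsilon,C>0$ with $d(z^i,z'^j)\ge\epsilon|i|-C$ for all $i,j$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The map $\chi$ is injective on edge stabilisers. Under the stated hypothesis, after inverting one element if necessary, a commutator of the two elements fixes an edge.

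(2) The first claim follows from the existence of $r_v$. The second is clear for hyperbolic elements and follows by induction for elliptic ones.

(3) Since $\chi$ is Lipschitz, it is enough to treat $i=j$, and then the statement is symmetric in $z,z'$. If they commute, apply (2) to $z^{-1}z'$. Suppose that they do not commute and that $z$ is hyperbolic. By (1), an orbit of $\langle z'\rangle$ has bounded projection to the axis of $z$, so the inequality already holds in $T$.

If $z,z'$ fix a common vertex, use induction and (2). In the remaining case their fixed trees are non-empty and disjoint. Let $e$ be the first edge of the segment joining the fixed tree of $z$ to that of $z'$, and let $v$ be its initial vertex. Then $z$ and $z_e$ are distinct monic elements fixing $v$. The line $m_{\bar e}$ separates an orbit of $\langle z\rangle$ in $X_v$ from an orbit of $\langle z'\rangle$, so the previous case gives the inequality.
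\end{proof}

In particular, distinct monic elements have no common non-trivial power.

\begin{defn}
A hyperbolic monic element is \emph{flat} if all edges of its axis have the same stabiliser, and \emph{skew} otherwise.
\end{defn}

Suppose that $\alpha$ is the axis of a flat element, with edge stabiliser $\langle y\rangle$. The elements acting on $\alpha$ by translations commute with $y$. They form a group $\langle y\rangle\times\langle u\rangle$, where $u\in\ker\chi$ translates non-trivially.

A skew element $z$ commutes with no other monic element. Otherwise some $1\ne u\in\ker\chi$ would commute with $z$ and translate its axis non-trivially. Then some $z^iu^j$ with $i\neq0$ would fix the axis pointwise, and all the $z_e$ along the axis would have a common power.

\begin{lemma}\label{lem:finite}
Let $P$ be layered, and let $\cZ$ be a finite union of conjugacy classes of monic elements.
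\begin{enumerate}
\item For each vertex group $A$, the set $\cZ\cap A$ is a finite union of conjugacy classes of $A$.
\item There is $J\ge1$ such that $|j|\le J$ whenever $1\neq u\in\ker\chi$ commutes with $z$ and $z,zu^j\in\cZ$.
\item Every fibre of $P$ is an edge generator.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $A$ be the stabiliser of $v$. If $z$ and $aza^{-1}$ lie in $A$ and $a\notin A$, then both fix edges at $v$. There are at most two $A$-orbits of such edges.

(2) If $z$ or $zu^j$ is hyperbolic, then $u$ translates its axis non-trivially. Translation lengths are bounded on $\cZ$, so $j$ is bounded. Otherwise the two elements, being elliptic and commuting, fix a common vertex. For $j\neq0$ this is the unique vertex fixed by $u^j$, so $u$ fixes it as well. Conclude by (1) and induction.

(3) The centraliser in $\ker\chi$ of a hyperbolic element acts freely on its axis by translations, so it is cyclic. Hence a fibre is elliptic. Either it fixes an edge, or it fixes a unique vertex and is a fibre of the stabiliser of that vertex. Conclude by induction.
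\end{proof}

\section{Automatic groups}

\subsection{Combings}

Let a group $P$ act freely and cocompactly on a connected, locally finite graph $X$. Our \emph{paths} are finite sequences of points, parametrized by integer time and constant after their end. Steps may jump a bounded distance or stand still. They are labelled by letters of a finite alphabet, and each letter determines the $P$-orbit of its step. Two paths \emph{$K$-fellow travel} if their lengths differ by at most $K$ and they are $K$-close at every time.

A group is \emph{automatic} if there is a regular language with exactly one word for each element, such that the paths from $1$ to adjacent elements fellow travel uniformly. This is equivalent to the usual definition, and it is invariant under passing to subgroups and overgroups of finite index \cite[Sections 2.3, 2.5 and 4.1]{ECH}. We use the following standard facts \cite[Sections 1.4 and 2.3]{ECH}.

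\begin{itemize}
\item[(W)] A finite automaton reading two words in parallel can check that the paths starting at two given points $K$-fellow travel, and can report the relative position of their endpoints. Regularity is preserved by Boolean operations and by existential quantification over one of the words.
\end{itemize}

\begin{defn}[\textbf{Combing from a line}]
Let $P$ be free-by-cyclic and let $X$ have a height function. Let $z$ be monic, let $m$ be an orbit of $\langle z\rangle$, and let $Y\subseteq X$ be a connected $z$-invariant subgraph. A \emph{combing of $Y$ from $m$} assigns to each $x\in Y$ a path $\gamma_x$ from $m$ to $x$, so that:
\begin{enumerate}
\item $\gamma_{zx}=z\gamma_x$, with the same labels;
\item the labels form a regular language;
\item paths to adjacent points fellow travel uniformly.
\end{enumerate}
The \emph{projection} of the combing is the Lipschitz function $p(x)=\chi(\gamma_x(0))$.
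\end{defn}

A combing of $X$ gives a combing of $P$ from $\langle z\rangle$, by restricting to one orbit and prefixing a letter. A combing of $P$ from $\langle z\rangle$ gives an automatic structure: follow $\langle z\rangle$ from $1$ to $z^{p(x)}$, and then follow $\gamma_x$.

The next lemma is all that we need from automaticity in order to obstruct it.

\begin{lemma}\label{lem:sublevel}
Let $G$ be automatic, and let $\ell(x)$ be the length of the word for $x$. There is $K$ such that $\ell$ is $K$-Lipschitz, and any $x,x'\in G$ are joined by an edge path of length at most $Kd(x,x')$ on which $\ell\le\max\{\ell(x),\ell(x')\}+K$.
\end{lemma}

\begin{proof}
The first claim is part of the definition. Let $c=\max\{\ell(x),\ell(x')\}$, and let $r(y)$ be the position at time $c$ of the path to $y$. The map $r$ is uniformly Lipschitz and fixes $x,x'$. A prefix of an accepted word can be completed to an accepted word by boundedly many letters, so $\ell(r(y))\le c+C$ for all $y$. Apply $r$ to a geodesic from $x$ to $x'$ and join consecutive images by geodesics.
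\end{proof}

\subsection{Combination theorem}

Rebbechi \cite{Reb} proved a biautomatic version of the following. We include a proof, since our peripheral structures are only automatic.

\begin{thm}\label{thm:relhyp}
A group $G$ that is hyperbolic relative to finitely many infinite automatic subgroups $P_i$ is automatic.
\end{thm}

\begin{proof}
Fix a finite symmetric generating set $S$ with word metric $d$. Let $\widehat G$ be the Cayley graph with a cone vertex added for each coset of each $P_i$, all edges having length one. We consider edge paths from $1$ that never immediately reverse an edge. When such a path passes from $a$ to $ah$ through a cone vertex, we call $h$ a \emph{syllable}.

Bounded coset penetration \cite[Theorem 3.23]{Osi} gives a constant $B$ with the following property. Suppose that $\alpha,\beta$ are each at most $4$ longer than a geodesic, that neither visits a cone vertex twice, and that they end at group elements at $d$-distance at most $1$. Then, with respect to $d$:
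\begin{itemize}
\item each group element on one path is $B$-close to one on the other;
\item a cone vertex visited by only one path has a syllable of length at most $B$;
\item at a cone vertex visited by both, the entry points are $B$-close, and so are the exit points.
\end{itemize}

Choose automatic structures on the $P_i$, over disjoint alphabets. By changing finitely many words, we may assume that each element of length at most $B$ is represented by a single letter. Encode a path by writing a letter of $S$ for each Cayley edge, and a marker $i$ on entering a cone vertex of $P_i$, followed by the word of the syllable. These encodings form a regular language.

Suppose that $\alpha,\beta$ are as above and share no cone vertex after they first separate. We claim that their encodings fellow travel uniformly. If they separate at a cone vertex, then the two syllables there have the same entry point and nearby exit points, so their words fellow travel. Every later syllable is short and takes two units of time. From then on, steps are $d$-bounded and time increases at the same rate as length in $\widehat G$. The claim now follows from the first property of $B$.

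Order the edges at a group element by a fixed order on $S$ and the markers. Order the exits from a cone vertex by the shortlex order on the words of the syllables. The \emph{canonical} path to a vertex of $\widehat G$ is the lexicographically first geodesic. Initial segments of canonical paths are canonical, so these paths form a tree. By the claim, the encodings of canonical paths to adjacent group elements fellow travel.

It remains to prove regularity. Let $\alpha$ be a non-canonical path whose proper initial segments are canonical, and let $\beta$ be the canonical path with the same end $v$. Then $\alpha$ is at most $2$ longer than $\beta$ and visits no cone vertex twice. After separating, the two paths meet only at $v$. If $v$ is a group element, the claim applies. If $v$ is a cone vertex, extend both paths to the same distant element of that coset. Their entry points are then $B$-close, and the proof of the claim applies to the encodings up to the last marker. In both cases the encodings fellow travel, and the numbers of edges of $\widehat G$ read up to any given time differ boundedly.

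Call a path \emph{refuted} if it has a competitor with the same end that fellow travels in this way and is shorter, or equally long and lexicographically earlier. By (W) and a bounded counter, refuted paths form a regular language. A path is canonical exactly when none of its initial segments is refuted.
\end{proof}

\section{Automaticity of layered groups}

In this section $P$ is layered, and $\cZ$ is a finite union of conjugacy classes of monic elements that contains all edge generators.

\subsection{Linear parametrizations}

\begin{defn}[\textbf{Linear parametrization}]
A \emph{linear parametrization} of $\cZ$ is a conjugation-invariant function $\lambda$ from $\cZ$ to the positive integers with the following property. Whenever $z\in\cZ$ commutes with $1\neq u\in\ker\chi$, there is $\sigma\in\Q$ such that
\begin{equation}\label{eq:param}
\lambda(z)\,|1+\sigma j|<\lambda(zu^j)\qquad\text{for all $j\neq0$ with $zu^j\in\cZ$.}
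\end{equation}
\end{defn}

Think of $\lambda(z)$ as the length of $z$. Then \eqref{eq:param} says that some linear projection of the plane $\langle z,u\rangle$ onto the line of $z$ strictly shortens every other element of $\cZ$ in that plane.

\begin{lemma}\label{lem:param}
If $P$ contains no trap, then $\cZ$ has a linear parametrization.
\end{lemma}

\begin{proof}
Let $\cZ_0=\cZ$, and let $\cZ_{r+1}$ consist of the elements of $\cZ_r$ that are between two elements of $\cZ_r$. This sequence stabilises at a conjugation-invariant set $S$ in which every member is between two members.

Suppose that $z\in S$, and that $u$ witnesses that $z$ is between two members. We may assume that $u$ is not a proper power. By Lemma~\ref{lem:finite}(2), the set $S\cap z\langle u\rangle$ has two extreme elements, and $z$ is between them. An extreme element is itself between two members of $S$. The witness for this is not a power of $u$, so it does not commute with $u$. Hence both extreme elements are fibres, and the fibres in $S$ form a trap. We conclude that $S$ is empty.

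Let $r(z)$ be the largest $r$ with $z\in\cZ_r$, and set $\mu(z)=(4J)^{-r(z)}$. Suppose that $z$ is between $z'=zu^{-i}$ and $z''=zu^j$, all three in $\cZ$. Then $\min\{r(z'),r(z'')\}<r(z)$ and $i,j\le J$, so
\[\frac{j\mu(z')+i\mu(z'')}{i+j}\ \geq\ \frac{4J\mu(z)}{2J}\ >\ \mu(z).\]
Thus $j\mapsto\mu(zu^j)$ is strictly convex where it is defined. It takes values in $(0,1]$, so there is a rational $s\in[-1,1]$ with $\mu(z)+sj<\mu(zu^j)$ for all relevant $j\ne0$. Setting $\lambda=J+\mu$, we get $0<\lambda(z)+sj<\lambda(zu^j)$. Take $\sigma=s/\lambda(z)$, and rescale $\lambda$ to make it integral.
\end{proof}

For each conjugacy class in $\cZ$, choose a representative $y$ and an orbit of $\langle y\rangle$ in $X$. The translates of these orbits are called \emph{lines}, and the translate by $a$ has \emph{generator} $aya^{-1}$. A combing from an orbit of $z\in\cZ$ is \emph{contracting} if there are $\rho<1$ and $C$ such that
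\begin{equation}\label{eq:contract}
\lambda(z)\,|p(y^nx)-p(x)|\ \le\ \rho\,\lambda(y)\,|n|+C
\end{equation}
whenever $x$ lies on a line with generator $y\neq z$. Since $p$ is Lipschitz, this property does not depend on the chosen orbits, and we may add finitely many further ones. It also passes from a combing of $X$ to the induced combing of $P$.

\begin{thm}\label{thm:layered}
Suppose that $\cZ$ has a linear parametrization $\lambda$. Then for every $z_0\in\cZ$, the group $P$ has a contracting combing from $\langle z_0\rangle$. In particular, $P$ is automatic.
\end{thm}

The proof occupies the rest of this section. The statement is trivial if $\ker\chi=1$. Otherwise, by Lemma~\ref{lem:finite}(1) and induction, it holds for the vertex groups, with the restriction of $\lambda$. So for each oriented edge $e$ ending at $v$ we have a contracting combing of $X_v$ from $m_e$, depending equivariantly on $e$.

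We choose the lines so that a line with elliptic generator lies in one vertex space, and a line with hyperbolic generator lies over the axis. In the latter case we join consecutive points by translates of a fixed path over the axis. We count the $m_e$ among the lines.

\subsection{Blocks}

The combings of the vertex spaces do not contract lines parallel to the base line. We therefore first merge the vertex spaces that share such a direction. For an oriented edge $e$, let $Y_e$ be the part of $X$ that is beyond $e$ and lies over the fixed tree of $z_e$. A combing of a subgraph is \emph{good} if \eqref{eq:contract} holds on every segment of a line that lies in the subgraph and whose generator $y\neq z$ is elliptic or flat.

\begin{lemma}\label{lem:block}
Each $Y_e$ has a good combing from $m_e$, depending equivariantly on $e$.
\end{lemma}

\begin{proof}
Let $e'\ne\bar e$ start at the end of $e$. Call $e'$ \emph{parallel} to $e$ if $z_{e'}=z_e$. In that case, by equivariance, the combing paths from $m_e$ to the points of $m_{\bar e'}$ all have the same label. Moreover, each of them fellow travels with its translate by $z_e$.

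For a given orbit of edges $e'$, these labels form a regular language. Indeed, one has to check that $z_e$ moves the endpoint $x$ to the next point of the line $m_{\bar e'}$ through $x$, which is possible by (W). The case $e'=\bar e$ accounts for a single word.

Let $x\in Y_e$, and let $e=e_0,\dots,e_n$ be the reduced edge path ending at the vertex below $x$. For $i<n$, let $w_i$ be the label of the paths from $m_{e_i}$ to $m_{\bar e_{i+1}}$. Let $w_n$ be the label of the path from $m_{e_n}$ to $x$. We define $\gamma_x$ to be the path ending at $x$ with label
\[w_0\,t_1\,w_1\cdots t_n\,w_n,\]
where the letter $t_i$ crosses a rung of $e_i$ and then changes the height by an integer $c_i$ along $m_{e_i}$.

We now choose the $c_i$. Call the axis of a flat element of $\cZ$, with either orientation, \emph{special}. There are finitely many orbits of special axes. By Lemma~\ref{lem:basic}(1), there is $R$ such that distinct special axes share no oriented segment with $R$ edges.

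Let $\alpha$ be special, with translation group $\langle z\rangle\times\langle u\rangle$. Here $z$ fixes $\alpha$, and $u\in\ker\chi$ translates it forwards by $\tau$ edges. Let $H$ be the total height gained by the words $w_i$ along one period of $u$. Choose $\sigma$ as in \eqref{eq:param}, invariantly over the orbit of $\alpha$, and set $\kappa(\alpha)=(-\sigma-H)/\tau$.

Put $\kappa_i=\kappa(\alpha)$ if $i\ge R$ and $e_{i-R+1},\dots,e_i$ is a segment of a special axis $\alpha$, and $\kappa_i=0$ otherwise. Finally, let
\[c_i=\lfloor\kappa_1+\dots+\kappa_i\rfloor-\lfloor\kappa_1+\dots+\kappa_{i-1}\rfloor .\]
A finite automaton can compute $c_i$. It has to watch for finitely many sequences of labels and remember a fraction with bounded denominator. So the language is regular.

Suppose that $x,x'$ are adjacent in one vertex space. The last parts of their paths fellow travel. The earlier parts differ by a bounded power of $z_e$, so they fellow travel by the first paragraph. If $x,x'$ are joined by a rung, then one path is a bounded extension of a translate of the other by a bounded power of $z_e$. Hence we have a combing.

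On each vertex space, its projection differs by a constant from the projection of that vertex space to its entry line. This gives \eqref{eq:contract} for elliptic $y$.

Let $y$ be flat. Apart from boundedly many points, a segment of its line splits into at most two pieces, each lying over a segment of a special axis directed away from $e$. On such a piece $y=z_eu^j$, and the combing paths gain height $-\sigma$ per period of $u$, up to a bounded total error. Therefore
\[p(y^nx)-p(x)=n(1+\sigma j)+O(1)\]
on each piece. Only finitely many cases arise, so \eqref{eq:param} gives \eqref{eq:contract} with some $\rho<1$.
\end{proof}

We also need a first block, adapted to $z_0$.

\begin{lemma}\label{lem:root}
If $z_0$ is elliptic, let $Y_0$ be the part of $X$ over its fixed tree. If $z_0$ is flat, let $Y_0$ be the part of $X$ over the fixed tree of the stabiliser $\langle y_0\rangle$ of an edge of its axis. Then $Y_0$ has a good combing from an orbit $m_0$ of $\langle z_0\rangle$.
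\end{lemma}

\begin{proof}
In the elliptic case, choose $m_0$ in a vertex space. By induction, this space has a contracting combing from $m_0$. Repeat the proof of Lemma~\ref{lem:block} with $m_0$ in place of $m_{e_0}$.

In the flat case, let $e_k$, $k\in\Z$, be the consecutive oriented edges of the axis. Its translation group is $Q=\langle z_0\rangle\times\langle u\rangle$ with $u\in\ker\chi$. The plane $\Pi=\bigcup m_{e_k}$ consists of finitely many $Q$-orbits, with representatives $b_1,\dots,b_s$. Let $m_0=\langle z_0\rangle b_1$, and choose $\sigma$ for $z_0$ and $u$ as in \eqref{eq:param}. To reach $z_0^iu^jb_r$, visit the points
\[z_0^{\,i+\lfloor\sigma j\rfloor-\lfloor\sigma j'\rfloor}u^{j'}b_1,\]
for $j'$ running from $0$ to $j$, and then jump to the endpoint. The steps are periodic in $j'$, so the labels form a regular language. Paths to nearby points of $\Pi$ fellow travel, and the initial height is $i+\sigma j+O(1)$. By \eqref{eq:param}, the inequality \eqref{eq:contract} holds on $\Pi$ for every $y\in\cZ\cap Q$ other than $z_0$. This includes $y=y_0$.

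Each $x\in Y_0$ lies in exactly one of the sets $Y_{e_k}\setminus Y_{e_{k+1}}$. Take its path from $m_{e_k}$ given by Lemma~\ref{lem:block}, and precede it by the path in $\Pi$ to its initial point. The words for $Y_{e_k}\setminus Y_{e_{k+1}}$ are those for $Y_{e_k}$ that avoid a certain prefix, and they depend periodically on $k$. So the language is regular. Fellow travelling is clear for adjacent points with the same $k$. If two points are joined by a rung of $e_{k+1}$, then both second parts have bounded length, and again the paths fellow travel.

It remains to check that the combing is good. A line over the axis has generator in $Q$ and is boundedly close to $\Pi$, so it satisfies \eqref{eq:contract}. Any other relevant segment has bounded projection to the axis, by Lemma~\ref{lem:basic}(1). Apart from boundedly many points, it therefore splits into at most two pieces, each inside one set $Y_{e_k}\setminus Y_{e_{k+1}}$. The projection to $m_{e_k}$ increases the $\lambda$-length of such a piece by at most a bounded amount, and the projection from $m_{e_k}$ to $m_0$ contracts.
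\end{proof}

We now partition the points of $X$ into \emph{blocks}.

If $z_0$ is elliptic or flat, then $Y_0$ is a block, with entry line $m_0$. Orient the remaining edges of $T$ away from it. The other blocks are the $Y_f$, with entry line $m_f$, where $f$ either leaves $Y_0$ or has a different stabiliser from the edge preceding it.

If $z_0$ is skew, orient all edges of $T$ away from its repelling end. The blocks are the $Y_f$ for which $f$ has a different stabiliser from the edge preceding it. Such edges occur periodically along the axis, so these blocks cover all points. Fix one such edge $f_0$ on the axis and a point $o\in m_{f_0}$ of height $0$, and put $m_0=\langle z_0\rangle o$.

In all cases the blocks form an oriented tree. If $Y_f$ is a child of $Y$, then $m_{\bar f}$ is a line in $Y$ whose generator is elliptic and differs from that of the entry line of $Y$. Up to translation there are finitely many block combings. We fix constants $\rho<1$ and $C_0$ for which all of them satisfy \eqref{eq:contract} on the lines $m_{\bar f}$. We also fix $K$ such that the lengths of the combing paths to consecutive points of any $m_{\bar f}$ differ by at most $K$.

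\subsection{Itineraries}

Choose an integer $M$ with $M(1-\rho)\ge K+1$.

\begin{defn}[\textbf{Itinerary}]
An \emph{itinerary} starts at a point of $m_0$, which lies on the entry line of a block. In each block that it visits, it does the following.
\begin{enumerate}
\item It \emph{slides} monotonically along the entry line, spending time $M\lambda(z)$ per unit of height, where $z$ is the generator of that line.
\item It follows a path of the combing of the block.
\item It stops, or it crosses a rung into a child block, using a letter reserved for this purpose.
\end{enumerate}
Its \emph{truncations} are its initial parts that end just before a crossing as in (3). We write $\ell(x)$ for the least length of an itinerary ending at $x$.
\end{defn}

The labels of itineraries form a regular language, because we can recognise whether an edge is parallel to the one preceding it. Truncations of shortest itineraries are shortest.

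If an itinerary visits a block $Y_k$, we write $h_k$ for the height at which it arrives or starts there, and $\lambda_k$ for the value of $\lambda$ on the generator of the entry line. Consider two itineraries with bounded slides that pass through the same consecutive blocks $Y_k,\dots,Y_n$. Applying \eqref{eq:contract} in each block and summing a geometric series gives
\begin{equation}\label{eq:decay}
\lambda_k|h_k-h_k'|\ \le\ \rho^{\,n-k}\lambda_n|h_n-h_n'|+C,
\end{equation}
where $C$ depends on the bound for the slides but not on $n-k$.

\begin{lemma}\label{lem:slides}
Shortest itineraries have bounded slides, and $\ell$ is Lipschitz.
\end{lemma}

\begin{proof}
Suppose that an itinerary crosses from $Y_k$ into $Y_{k+1}$ and then slides through height $\delta$. Instead, cross at the height where this slide ends, and adjust the slide in $Y_k$. This saves $M\lambda_{k+1}|\delta|$. It costs at most $K|\delta|$ in the combing path of $Y_k$, and at most $M(\rho\lambda_{k+1}|\delta|+C_0)$ in the slide in $Y_k$. By the choice of $M$, the length drops by at least $|\delta|-MC_0$. So $|\delta|\le MC_0$ in a shortest itinerary.

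Now consider the first slide. If $z_0$ is not skew, it can be omitted by moving the starting point. If $z_0$ is skew, fix a path $\omega$ from $z_0^{-1}o$ to $o$ consisting of an itinerary followed by a crossing. Prefix the appropriate translate of $\omega$ and make the exchange above. This shows that the first slide is bounded too.

If $x,x'$ are adjacent in one block, changing the last slide and the last combing path shows that $|\ell(x)-\ell(x')|$ is bounded. Suppose that a rung joins $x$ to a point $x'$ of a child block. Extending an itinerary gives $\ell(x')\le\ell(x)+C$. Conversely, a shortest itinerary to $x'$ arrives or starts on the entry line boundedly close to $x'$. If it arrives there, its last truncation ends close to $x$ in the same block, so $\ell(x)\le\ell(x')+C$. If it starts there, then $x$ is close to $m_0$. Since $\ell$ is $z_0$-invariant, $\ell(x)$ is then bounded.
\end{proof}

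\begin{lemma}\label{lem:combing}
For each $x$, choose the shortest itinerary to $x$ with lexicographically first label. These paths form a combing of $X$ from $m_0$.
\end{lemma}

\begin{proof}
Let $R$ bound the slides of shortest itineraries. Call an itinerary \emph{tight} if its slides are at most $R$ and its truncations are shortest. We claim that tight itineraries to equal or adjacent points fellow travel uniformly.

If the endpoints lie in different blocks, we remove the bounded last part of the itinerary that ends in the child block. (If it starts in that block, the two endpoints are close to $m_0$ and both itineraries have bounded length.) So we may assume that the endpoints are boundedly close inside one block. The arrival heights in this block then differ boundedly. By \eqref{eq:decay}, the same holds in every block that both itineraries visit.

Each arrival time is either $0$, at a point of $m_0$, or one more than the value of $\ell$ just before the crossing. By Lemma~\ref{lem:slides}, corresponding arrival times differ boundedly. In particular, if one itinerary starts in an earlier block than the other, then its additional initial part has bounded length. Inside each common block, the slides are bounded and the combing paths fellow travel. This proves the claim.

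Let $\mathcal N$ be the regular language of itineraries with slides at most $R$. Call a word of $\mathcal N$ \emph{refuted} if a shorter itinerary in $\mathcal N$ has the same endpoint and fellow travels with it, with the constant from the claim. The two starting points then differ by a bounded power of $z_0$, so refuted words form a regular language by (W).

If a word of $\mathcal N$ is not shortest, consider the first among its truncations and itself that is not shortest. This itinerary is tight, so it is refuted by the claim. Hence a word of $\mathcal N$ is shortest exactly when neither it nor any of its truncations is refuted, which is a regular condition. By the claim and (W) again, selecting the lexicographically first word preserves regularity. The construction is $z_0$-equivariant.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:layered}]
It remains to show that the combing of Lemma~\ref{lem:combing} is contracting. Consider a line with generator $y\neq z_0$. Since $p$ is Lipschitz, we may discard boundedly many of its points, and we may treat boundedly many pieces separately.

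\textit{Case 1: $z_0$ is not skew, and $y$ is elliptic or flat.} An elliptic line lies in one block. A flat line, apart from boundedly many points, lies in at most two blocks. So we may assume that the segment from $x$ to $y^nx$ lies in one block $Y_k$.

If $y$ is not the generator of its entry line, then goodness gives $\lambda_k|h_k-h'_k|\le\rho'\lambda(y)|n|+C$ for some fixed $\rho'<1$. If $y$ is that generator, then $k\geq1$, and equivariance gives $\lambda_k|h_k-h_k'|\le\lambda(y)|n|+C$. In both cases \eqref{eq:decay}, applied from $Y_0$ to $Y_k$, gives \eqref{eq:contract}.

\textit{Case 2: $z_0$ is not skew, and $y$ is skew.} We show that $p$ has bounded diameter on the line. The axis of $y$ splits into two rays directed away from $Y_0$. After a bounded initial part, each ray crosses a periodic sequence of blocks $Y_a,Y_{a+1},\dots$, whose entry edges lie on the ray.

Choose periodically a point $b_k$ on the entry line of $Y_k$ that is boundedly close to our line. By periodicity, a sequence of slides and combing paths arriving successively at $b_a,b_{a+1},\dots$ has bounded slides. Compare it with the chosen itinerary to a point of our line in one of these blocks. By \eqref{eq:decay}, the latter arrives in $Y_a$ at height $\chi(b_a)+O(1)$. Applying \eqref{eq:decay} once more shows that $p$ has bounded diameter on this part of the line.

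\textit{Case 3: $z_0$ is skew.} Then $y$ does not commute with $z_0$. By Lemma~\ref{lem:basic}(1), the line has bounded projection to the axis of $z_0$. After translating by a power of $z_0$, we may assume that the line and its connecting paths lie beyond $f_0$, and that $p\le C$ on the line.

Extend each chosen itinerary backwards indefinitely by translates of $\omega$. The extensions have bounded slides. By \eqref{eq:decay}, the extensions for two adjacent points beyond $f_0$ cross $f_0$ at boundedly close heights. So the extensions for $x$ and $x'=y^nx$ cross $f_0$ at heights differing by at most $C(|n|+1)$. By \eqref{eq:decay}, they cross $z_0^if_0$ at boundedly close heights when
\[i=\min\{p(x),0\}-\lceil C\log(|n|+2)\rceil .\]
The extension for $x$ passes through $z_0^io$, so the one for $x'$ passes close to that point. If $p(x')<i$, then the itinerary of $x'$ itself passes there. Since $\ell$ is bounded near $m_0$, its part up to that crossing has bounded length. In either case $p(x')\ge i-C$. By symmetry,
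\[|p(x')-p(x)|\le C\log(|n|+2),\]
which implies \eqref{eq:contract}.
\end{proof}

\section{Automaticity of free-by-cyclic groups}

We now show that traps obstruct automaticity, and then deduce the results of the introduction.

\subsection{Axial projections}

\begin{defn}
Let $g$ be an element of a finitely generated group $H$. An \emph{axial projection} for $g$ is a Lipschitz map $\pi\colon H\to\Z$ such that $\pi(gx)=\pi(x)+1$ and, for some $C$,
\begin{equation}\label{eq:axial}
|\pi(x)-\pi(y)|>C\quad\Longrightarrow\quad d(x,g^{\pi(x)})\le C\,d(x,y).
\end{equation}
\end{defn}

\begin{lemma}\label{lem:extend}
Let $A\le H$ be undistorted, and let $\pi$ be an axial projection for $g$ in $A$, extended $g$-equivariantly to $H$. Suppose that, for all $x,y\in H$, either $|\pi(x)-\pi(y)|$ is bounded, or a geodesic from $x$ to $y$ passes boundedly close to points $x',y'\in A$ for which $\pi(x')-\pi(x)$ and $\pi(y')-\pi(y)$ are bounded. Then the extension is axial.
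\end{lemma}

\begin{proof}
In the second alternative, $d_A(x',y')$ and $d(x,x')$ are at most $Cd(x,y)$. The Lipschitz property and \eqref{eq:axial} for $x,y$ follow from those for $x',y'$.
\end{proof}

\begin{lemma}\label{lem:axial}
Let $P$ be layered, and suppose that $g\in\ker\chi$ commutes with no monic element. Then $g$ has an axial projection $\pi$ in $P$ such that, for every monic $z$, the sets $\pi(a\langle z\rangle)$ have diameter bounded independently of $a\in P$.

If $P$ is a peripheral subgroup of a relatively hyperbolic group $G$, then $\pi$ extends to an axial projection in $G$.
\end{lemma}

\begin{proof}
The hypothesis excludes $\ker\chi=1$. We argue by induction and work in $X$.

Suppose that $g$ is hyperbolic. Project $X$ to $T$ and then to the axis of $g$. Let $\pi$ record which translate of a fundamental segment is hit. If all edges of the axis had the same stabiliser, then $g$ would commute with its generator. So the axis contains edges $e,e'$ with $z_e\neq z_{e'}$.

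If $|\pi(x)-\pi(y)|$ is large, then a geodesic from $x$ to $y$ meets both $g^nm_e$ and $g^nm_{e'}$, for some $n$ boundedly close to $\pi(x)$. By Lemma~\ref{lem:basic}(3), it does so within distance $Cd(x,y)$ of $g^n$. This proves \eqref{eq:axial}. The bound on $\pi(a\langle z\rangle)$ is clear if $z$ is elliptic. If $z$ is hyperbolic, it follows from Lemma~\ref{lem:basic}(1), since $g$ does not commute with $aza^{-1}$.

Suppose now that $g$ fixes a vertex $v$. Take the projection on $X_v$ given by induction, and compose it with $r_v$. For each edge $e$ starting at $v$, the result has bounded diameter on the set of points beyond $e$, since $r_v$ sends this set to $m_{\bar e}$. A geodesic that leaves this set meets $m_{\bar e}$. Hence Lemma~\ref{lem:extend} applies.

If $z$ is elliptic, then $a\langle z\rangle$ is boundedly close to a monic line in one vertex space. The bound follows by induction if this space is $X_v$, and from the previous paragraph otherwise. If $z$ is hyperbolic, then apart from boundedly many consecutive points, $a\langle z\rangle$ consists of two rays, each beyond a single edge starting at $v$. The bound follows again.

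For the last statement, compose $\pi$ with a $P$-equivariant closest-point projection $r\colon G\to P$. Peripheral subgroups are undistorted \cite{Osi}. If $d(r(x),r(y))$ exceeds a fixed constant, then every geodesic from $x$ to $y$ passes boundedly close to $r(x)$ and $r(y)$ \cite[Lemma 1.15]{Sis}. Apply Lemma~\ref{lem:extend}.
\end{proof}

\subsection{Traps obstruct automaticity}

Let $G$ be prepared. Since $G$ is torsion-free, its peripheral subgroups form a malnormal family, and every $\Z^2$ is conjugate into one of them \cite{Osi}. So every fibre lies, together with its centraliser, in a conjugate of a peripheral subgroup. By Lemma~\ref{lem:finite}(3), there are finitely many conjugacy classes of fibres.

For a trap $S$, write $z\to z'$ if $z\in S$ is between $z'$ and $z''$ for some $z',z''\in S$.

\begin{lemma}\label{lem:chain}
Let $S$ be a trap in a prepared group $G$. There are $g\in F$ and a chain $z_0\to z_1\to\dots\to z_r=gz_0g^{-1}$, with $r\ge1$, such that $g$ has an axial projection in $G$ that is bounded on $\langle z_0\rangle$.
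\end{lemma}

\begin{proof}
Build an infinite chain $z_0\to z_1\to\cdots$, and put $u_i=z_i^{-1}z_{i+1}$. Both $u_{i-1}$ and $u_i$ lie in the centraliser of $z_i$ in $F$, which is a non-abelian free group. Conjugating the choice of $z_{i+1}$ by an element of this group, we arrange that $u_i$ does not commute with $u_{i-1}$.

Two terms of the chain are conjugate. After renumbering, $z_r=gz_0g^{-1}$. Multiplying $g$ on the right by an element of the centraliser of $z_0$, we arrange that $g\in F$ and that $gu_0g^{-1}$ does not commute with $u_{r-1}$.

Since $z_{i+1}^n=z_i^nu_i^n$, we have
\[z_0^{-n}gz_0^n=u_0^nu_1^n\cdots u_{r-1}^n\,g .\]
The axes in a Cayley tree of $F$ of two non-commuting elements have bounded overlap. So the cancellation between cyclically consecutive powers on the right is bounded independently of $n$, and the cyclically reduced length tends to infinity. If $g$ commuted with a monic element, then all the elements $z_0^{-n}gz_0^n$ would be conjugate to $g$ in $F$. Hence $g$ commutes with no monic element.

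Let $P$ be the conjugate of a peripheral subgroup that contains $z_0$. By malnormality, it contains $z_1,\dots,z_r$, and therefore also $g$. Apply Lemma~\ref{lem:axial}.
\end{proof}

\begin{prop}\label{prop:trap}
A prepared group that contains a trap is not automatic.
\end{prop}

\begin{proof}
Suppose that $G$ is automatic, and let $\ell$ be as in Lemma~\ref{lem:sublevel}. For monic $z$, set
\[s_z(n)=\max_{x\in G}\bigl(\ell(xz^n)-\ell(x)\bigr),\qquad \nu(z)=\lim_{n\to\infty}s_z(n)/n .\]
The sequence $s_z$ is subadditive. So the limit exists, $s_z(n)\ge\nu(z)n$, and $s_z(h)\le\nu(z)h+o(n)$ uniformly for $0\le h\le n$. The function $\nu$ is conjugation-invariant because $\ell$ is Lipschitz. It is positive because $\ell(z^n)$ grows linearly.

If $z$ is between $z'=zu^{-i}$ and $z''=zu^j$, then $z^{i+j}=z'^jz''^i$. Hence
\[(i+j)\nu(z)\le j\nu(z')+i\nu(z'').\]
It follows that the elements of a trap at which $\nu$ is largest form a trap $S$. Write $\nu$ for their common value, and take $z_0$, $g$ and an axial projection $\pi$ from Lemma~\ref{lem:chain}.

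\textit{Step 1: the maximal slope spreads.} Let $s_{z_0}(n)$ be attained at $x_n$, and put $a_n=x_nz_0^n$. Call $z\in S$ \emph{steep} if there is $c>0$ such that
\[\ell(a_nz^{-h})\le\ell(a_n)-\nu h+o(n)\qquad\text{uniformly for }0\le h\le cn .\]
The element $z_0$ is steep, since $\ell(x_nz_0^{n-h})\le\ell(x_n)+\nu(n-h)+o(n)$ and $\ell(x_n)\le\ell(a_n)-\nu n$.

Suppose that $z$ is steep and is between $z',z''\in S$, with $i,j$ as above. Then $z'^{-jh}=z^{-(i+j)h}z''^{\,ih}$. For $0\le(i+j)h\le cn$, this gives
\[\ell(a_nz'^{-jh})\le\ell(a_nz^{-(i+j)h})+s_{z''}(ih)\le\ell(a_n)-\nu jh+o(n).\]
Since $\ell$ is Lipschitz, $z'$ is steep. The same holds for $z''$. Following the chain and its conjugates by powers of $g$, we see that $g^kz_0g^{-k}$ is steep for every $k\geq0$.

\textit{Step 2: a short detour.} Fix $k$. Choose $c$ that works for both $z_0$ and $g^kz_0g^{-k}$, and put $h=\lfloor cn\rfloor$ with $n$ large. The points $a_nz_0^{-h}$ and $a_ng^kz_0^{-h}g^{-k}$ are at distance at most $2h|z_0|+2k|g|$, and both satisfy $\ell\le\ell(a_n)-\nu h/2$. Join them using Lemma~\ref{lem:sublevel}. Since $\ell$ is Lipschitz, this path stays at a distance from $a_n$ proportional to $h$.

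Translate it by $a_n^{-1}$ and append a path labelled $g^k$. We obtain a constant $L$, \emph{independent of $k$}, with the following property. For arbitrarily large $h$, some path of length at most $Lh$ joins $z_0^{-h}$ to $g^kz_0^{-h}$ and avoids the ball of radius $h/L$ about $1$.

\textit{Step 3: the contradiction.} From now on $C$ depends only on $\pi$ and $z_0$. At the two ends of this path, $\pi$ is within $C$ of $0$ and of $k$ respectively. As $\pi$ is Lipschitz, there is a subpath on which $0\le\pi\le k$ and across which $\pi$ increases by at least $k-C$. For large $h$, every point $x$ of this subpath satisfies
\[d(x,g^{\pi(x)})\ge h/L-k|g|\ge h/(2L).\]
Cut the subpath into at most $4CL^2+1$ pieces of length less than $h/(2CL)$. By \eqref{eq:axial}, the function $\pi$ changes by at most $C$ across each piece. Thus $k-C\le C(4CL^2+1)$, which is false for large $k$.
\end{proof}

\subsection{Characterizations of automaticity}

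\begin{thm}\label{thm:prepared}
Let $G$ be a prepared free-by-cyclic group. The following are equivalent.
\begin{enumerate}
\item $G$ is automatic.
\item $G$ contains no trap.
\item In each peripheral subgroup, the set of edge generators has a linear parametrization.
\end{enumerate}
\end{thm}

\begin{proof}
\fbox{$1\Rightarrow2$} This is Proposition~\ref{prop:trap}.

\fbox{$2\Rightarrow3$} The conjugates of a trap in a peripheral subgroup would form a trap in $G$. So Lemma~\ref{lem:param} applies.

\fbox{$3\Rightarrow1$} Each peripheral subgroup is infinite cyclic or is automatic by Theorem~\ref{thm:layered}. Conclude by Theorem~\ref{thm:relhyp}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $N_0$ be as in Theorem~\ref{thm:structure}. If $G_N$ contains no trap for some multiple $N$ of $N_0$, then $G_N$ is automatic by Theorem~\ref{thm:prepared}, and hence so is $G$.

Conversely, suppose that $S$ is a trap in some $G_N$. Then $\{z^{N_0}:z\in S\}$ is a trap in the prepared group $G_{NN_0}$. This group is not automatic, and hence neither is $G$.
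\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:intro}]
(1) There is a procedure that halts exactly when a given finite presentation defines an automatic group \cite[Chapter 5]{ECH}. If $G$ is not automatic, then $G_{N_0}$ contains a trap, which consists of finitely many conjugacy classes. Such a trap has a finite certificate. For a representative of each class, the certificate lists two non-commuting elements of $F$ that centralise it, together with the element $u$, the exponents and the conjugators that place it between two members. Certificates can be checked using the solution to the word problem. Run the procedure in parallel with a search through all $N$ and all certificates.

(2) By the flat torus theorem \cite[Theorem II.7.1]{BH}, translation length restricts to a Euclidean norm on each $\Z^2$. So if $z$ is between $z'$ and $z''$, its translation length is strictly less than the larger of theirs. A trap in $G_{N_0}$ would have a member of maximal translation length, which is impossible.

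(3) A member of a trap and two members that it is between would be three elements of the excluded kind.
\end{proof}

\begin{thebibliography}{BGGH25}

\bibitem[BGSS91]{BGSS} G. Baumslag, S. M. Gersten, M. Shapiro and H. Short, Automatic groups and amalgams, \emph{J. Pure Appl. Algebra} 76 (1991).

\bibitem[BFH05]{BFH} M. Bestvina, M. Feighn and M. Handel, The Tits alternative for $\m{Out}(F_n)$ II: a Kolchin type theorem, \emph{Ann. of Math.} 161 (2005).

\bibitem[BGGH25]{BGGH} E. Bongiovanni, P. Ghosh, F. G\"ultepe and M. Hagen, Characterizing hierarchically hyperbolic free by cyclic groups, arXiv:2508.15738.

\bibitem[BG10]{BG} M. R. Bridson and D. Groves, The quadratic isoperimetric inequality for mapping tori of free group automorphisms, \emph{Mem. Amer. Math. Soc.} 203 (2010).

\bibitem[BH99]{BH} M. R. Bridson and A. Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

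\bibitem[BV06]{BV} M. R. Bridson and K. Vogtmann, Automorphism groups of free groups, surface groups and free abelian groups, in \emph{Problems on mapping class groups and related topics}, Proc. Sympos. Pure Math. 74, 2006.

\bibitem[Bri00]{Bri} P. Brinkmann, Hyperbolic automorphisms of free groups, \emph{Geom. Funct. Anal.} 10 (2000).

\bibitem[DL22]{DL} F. Dahmani and R. Li, Relative hyperbolicity for automorphisms of free products and free groups, \emph{J. Topol. Anal.} 14 (2022).

\bibitem[Del26]{Del} L. Delage, Which $F_3$-by-$\Z$s are CAT(0)?, arXiv:2602.08759.

\bibitem[ECH+92]{ECH} D. B. A. Epstein, J. W. Cannon, D. F. Holt, S. V. F. Levy, M. S. Paterson and W. P. Thurston, \emph{Word processing in groups}, Jones and Bartlett, 1992.

\bibitem[GL07]{GL} F. Gautero and M. Lustig, The mapping-torus of a free group automorphism is hyperbolic relative to the canonical subgroups of polynomial growth, preprint, 2007.

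\bibitem[Ger94]{Ger} S. M. Gersten, The automorphism group of a free group is not a CAT(0) group, \emph{Proc. Amer. Math. Soc.} 121 (1994).

\bibitem[Gho23]{Gho} P. Ghosh, Relative hyperbolicity of free-by-cyclic extensions, \emph{Compos. Math.} 159 (2023).

\bibitem[HRSS22]{HRSS} M. Hagen, J. Russell, A. Sisto and D. Spriano, Equivariant hierarchically hyperbolic structures for 3-manifold groups via quasimorphisms, arXiv:2206.12244.

\bibitem[HH99]{HH} D. F. Holt and D. F. Hurt, Computing automatic coset systems and subgroup presentations, \emph{J. Symbolic Comput.} 27 (1999).

\bibitem[MM99]{MM} H. Masur and Y. Minsky, Geometry of the complex of curves I: hyperbolicity, \emph{Invent. Math.} 138 (1999).

\bibitem[NS95]{NS} W. D. Neumann and M. Shapiro, Automatic structures, rational growth, and geometrically finite hyperbolic groups, \emph{Invent. Math.} 120 (1995).

\bibitem[NR98]{NR} G. A. Niblo and L. D. Reeves, The geometry of cube complexes and the complexity of their fundamental groups, \emph{Topology} 37 (1998).

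\bibitem[Osi06]{Osi} D. Osin, Relatively hyperbolic groups: intrinsic geometry, algebraic properties, and algorithmic problems, \emph{Mem. Amer. Math. Soc.} 179 (2006).

\bibitem[Reb01]{Reb} D. Y. Rebbechi, \emph{Algorithmic properties of relatively hyperbolic groups}, PhD thesis, Rutgers University, 2001.

\bibitem[RS20]{RS} B. Robbio and D. Spriano, Hierarchical hyperbolicity of hyperbolic-2-decomposable groups, arXiv preprint, July 2020.

\bibitem[Sis13]{Sis} A. Sisto, Projections and relative hyperbolicity, \emph{Enseign. Math.} 59 (2013).

\end{thebibliography}

\end{document}
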